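# Forcing positive partition relations at $\omega_2$ and other successors of regular cardinals

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mu$ be regular and uncountable. From large cardinals we obtain a model in which $\mu^+\to(\mu^+,\mu+n)^2$ for every finite $n$, Shelah's principle $\mathrm{Pr}_1(\mu^+,\mu^+,2,\mu)$ fails, and $\mu^+$ is a union of $\mu$ rainbow sets for every coloring of pairs whose color classes have size less than $\mu$. This answers questions of Abraham–Cummings–Smyth, Garti–Zhang and Shelah, and consistently improves the Erdős–Rado relation $\mu^+\to(\mu^+,\mu+1)^2$.

## 1. Introduction

A set is *rainbow* for a coloring of pairs if all its pairs get different colors. In 1983 Todorčević [T1] built a model in which $\omega_1\to(\omega_1,\alpha)^2$ for all $\alpha<\omega_1$, and in which $\omega_1$ is a countable union of rainbow sets for every finite-to-one coloring. His arguments rely on the finiteness of the forcing conditions. We prove a counterpart of his theorem above $\omega_1$.

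**Theorem 1.** Let $\mu$ be regular and uncountable. Let $\kappa>\mu$ be $\kappa^+$-supercompact, with $2^\kappa=\kappa^+$. There is a $\mu$-closed, $\kappa^+$-c.c. forcing extension in which $\kappa=\mu^+$, $2^{<\mu}=\mu$, and the following hold.

1. If every color class of $f:[\kappa]^2\to\kappa$ has size less than $\mu$, then $\kappa$ is a union of $\mu$ rainbow sets.
2. For every graph on $\kappa$, either there is an independent set of size $\kappa$, or there is an unbounded $A\subseteq\kappa$ such that for every $\gamma<\kappa$, some $F\subseteq\kappa\setminus\gamma$ of size less than $\mu$ contains a neighbor of every point of $A\cap\gamma$.
3. $\mu^+\to(\mu^+,\mu+n)^2$ for every $n<\omega$.
4. $\mathrm{Pr}_1(\mu^+,\mu^+,2,\mu)$ fails.

Statement (3) says that every graph on $\mu^+$ has an independent set of size $\mu^+$ or a clique of order type $\mu+n$.

The principle $\mathrm{Pr}_1(\kappa,\kappa,\theta,\chi)$ asserts that there is $c:[\kappa]^2\to\theta$ with the following property. For every $i<\theta$ and every family of $\kappa$ pairwise disjoint subsets of $\kappa$ of a fixed order type less than $\chi$, there are $a<b$ in the family with $c[a\times b]=\{i\}$.

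### Previous results and what is new

**Rainbow sets.** Abraham, Cummings and Smyth [ACS] showed that, under CH, countable-to-one colorings of $[\omega_2]^2$ have rainbow sets of every order type below $\omega_2$. They asked whether it is consistent that every 2-bounded coloring has a rainbow set of size $\aleph_2$. Garti and Zhang [GZ] asked whether the rainbow set can even be stationary in $\omega_2$.

Improving [GZ], Jakob and Zhang [JZ] consistently obtained closed rainbow sets of type $\omega_1$ for all countable-to-one colorings. They also showed, under a game-theoretic hypothesis, how to force a partition of $\omega_2$ into $\aleph_1$ rainbow sets for *one given* coloring. They left the question of [ACS] open and identified iteration as the main obstacle. Part (1) answers both questions positively: every stationary set has a stationary rainbow subset.

**The Erdős–Rado theorem.** If $\mu$ is regular and $2^{<\mu}=\mu$, then $\mu^+\to(\mu^+,\mu+1)^2$ [ER]. Baumgartner, Hajnal and Todorčević [BHT] obtained $\mu+n$ as the second goal, with the first goal reduced to the ordinal $\mu^{\omega+2}+1$. On the other hand, $\mu^+\to(\mu^+,\mu+2)^2$ fails if $2^\mu=\mu^+$ (Hajnal [H]) or if there is a $\mu^+$-Suslin tree (Raghavan and Todorčević [RT]). Question 6 of [RT] asks when such relations can hold. I know of no earlier model of $\mu^+\to(\mu^+,\mu+2)^2$ for any uncountable $\mu$. Part (3) gives, in particular, the consistency of
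$$\omega_2\to(\omega_2,\omega_1+2)^2 .$$

**Strong colorings.** Shelah [S1] proved $\mathrm{Pr}_1(\aleph_2,\aleph_2,\aleph_2,\aleph_0)$ in ZFC. He asked whether $\mathrm{Pr}_1(\mu^+,\mu^+,\mu^+,\mu)$ holds for $\mu=\aleph_1$, and whether it holds for inaccessible $\mu$; see the introduction of [RZ]. It follows from a nonreflecting stationary set of ordinals of cofinality less than $\mu$ (Shelah [S2]), and from $\square(\mu^+)$ (Rinot and Zhang [RZ]). Part (4) shows that both of Shelah's questions consistently have negative answers, even with two colors.

Section 7 shows that at $\omega_2$ part (3) is sharp in the presence of (1), and that some large cardinal assumption is necessary.

### Method

As in [T1], we first add fast clubs and then iterate posets of small approximations separated by these clubs. The preparation uses Mitchell-style mixed supports [M], with Silver-shaped conditions as in [GZ]. Proving a chain condition by reflection from a large cardinal goes back to Laver and Shelah [LS].

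The new ingredient is the iteration argument of Section 4. Each obstruction to amalgamating two conditions is given an ordinal deadline, and obstructions are removed in order of their deadlines. The fast clubs ensure that only one coordinate is responsible for each deadline.

### Conventions

Fix $\mu$ and $\kappa$ as in Theorem 1. Fix $j:V\to M$ with critical point $\kappa$, such that $j(\kappa)>\kappa^+$ and $M$ is closed under $\kappa^+$-sequences.

A set is *small* if it has size less than $\mu$. An ordinal is *long* if it has cofinality at least $\mu$. A poset is *$\lambda$-closed* if decreasing sequences of length less than $\lambda$ have lower bounds. Every extension of $V$ considered below lies inside a $\mu$-closed extension. Thus "small" and "long" are absolute, and small sequences of elements of $V$ belong to $V$.

## 2. The preparation

Let $I$ be the set of inaccessible cardinals strictly between $\mu$ and $\kappa$. For $\xi\le\kappa^+$, let $\mathbb C_\xi$ consist of the functions $c$ on $\xi\times I$ such that:

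- $c(\zeta,\lambda)\in{}^{<\mu}(\lambda^+)$;
- the set $\{\zeta:c(\zeta,\lambda)\ne\emptyset\}$ has size less than $\lambda$, and is empty for all but a small set of $\lambda$.

Order $\mathbb C_\xi$ by coordinatewise extension. Small decreasing sequences have infima, given by unions.

The poset $\mathbb C_\xi$ is $\kappa$-c.c. Given conditions $c_\alpha$ for $\alpha\in I$, rename the first coordinates they use so that these lie in $\kappa$. The nontrivial part of $c_\alpha\restriction(\alpha\times\alpha)$ belongs to $V_\alpha$, so it is constant on a stationary set. If $\alpha<\beta$ are in this set and the support of $c_\alpha$ lies in $\beta\times\beta$, then $c_\alpha$ and $c_\beta$ are compatible.

Jensen's fast club forcing $\mathbb J$ consists of pairs $(\alpha,E)$ with $\alpha<\kappa$ and $E$ club in $\kappa$. Put $(\alpha',E')\le(\alpha,E)$ if $\alpha'\ge\alpha$, $E'\subseteq E$ and $E'\cap\alpha=E\cap\alpha$. Conditions with the same *stem* $(\alpha,E\cap\alpha)$ are compatible. A decreasing sequence of length less than $\kappa$ has infimum $(\sup\alpha_i,\bigcap E_i)$. The generic club is contained, modulo a bounded set, in every ground-model club.

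Define $\mathbb S_\xi$ for $\xi\le\kappa^+$, and $\mathbb S_\xi^+$ and $\mathcal T_\xi$ for $\xi<\kappa^+$, by recursion.

- A condition of $\mathbb S_\xi$ is a pair $(c,r)$ with $c\in\mathbb C_\xi$ and $r\in\prod_{\zeta<\xi}\mathcal T_\zeta$, where $r$ has fewer than $\kappa$ nontrivial entries.
- $\mathbb S_\xi^+$ is defined in the same way, but with $c\in\mathbb C_{\xi+1}$.
- In both posets, $(c',r')\le(c,r)$ if $c'\le c$ and $(c'\restriction(\zeta+1),r'\restriction\zeta)\Vdash r'(\zeta)\le r(\zeta)$ for all $\zeta<\xi$.
- $\mathcal T_\xi$ contains one representative, up to forced equality, of each $\mathbb S_\xi^+$-name for a member of the $\mathbb J$ of that extension.

If $t\le s\restriction\zeta$ in $\mathbb S_\zeta$, let $t\wedge s$ be $t$ followed by the part of $s$ from $\zeta$ on. This is the infimum of $t$ and $s$.

**Lemma 2.1.** The posets $\mathbb S_\xi$ and $\mathbb S_\xi^+$ have infima of small decreasing sequences, preserve the regularity of $\kappa$, are $\kappa^+$-c.c., and have size at most $\kappa^+$. Also $|\mathcal T_\xi|\le\kappa^+$.

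*Proof.* We use induction on $\xi$. Infima are taken coordinatewise.

Write $r'\le^*r$ if the trivial condition forces $r'(\zeta)\le r(\zeta)$ for every $\zeta$. This ordering is $\kappa$-closed. If $(c',r')\le(c,r)$, there is $r''\le^*r$ with $(c',r'')\le(c',r')$: let $r''(\zeta)$ name $r'(\zeta)$ if this extends $r(\zeta)$, and $r(\zeta)$ otherwise. We call this *mixing*.

Let $\mathbb C$ be the first factor of the poset in question. Given $r$ and a name $\dot x$ for an ordinal, use mixing to build an antichain of conditions $c_i\in\mathbb C$ and a $\le^*$-decreasing sequence $r_i\le^*r$ such that $(c_i,r_i)$ decides $\dot x$. The antichain becomes maximal in fewer than $\kappa$ steps. Hence for some $r'\le^*r$, the condition $(\emptyset,r')$ forces $\dot x$ to equal a $\mathbb C$-name. By repetition, the same holds when $\dot x$ names a sequence of fewer than $\kappa$ ordinals. So $\kappa$ remains regular.

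Apply this to the stems of all nontrivial entries of $r$, repeat $\omega$ times, and take the infimum. We obtain a dense set of conditions $(c,r)$ such that, for each $\zeta$, $(\emptyset,r\restriction\zeta)$ forces the stem of $r(\zeta)$ to equal a $\mathbb C_{\zeta+1}$-name. For each $\zeta$ there are only $\kappa$ such names, up to equivalence. Among $\kappa^+$ such conditions, the $\Delta$-system lemma gives two that have the same $\mathbb C$-entries and the same stem names at every coordinate they both use. These two are compatible.

The size bounds follow by counting nice names, since $(\kappa^+)^\kappa=\kappa^+$. ∎

**Lemma 2.2.** There are $m\in j(\mathbb S_{\kappa^+})$ and, for $\xi<\kappa^+$, maps
$$\pi:\mathbb S_\xi^*=\{s\in j(\mathbb S_\xi):s\le m\restriction j(\xi)\}\longrightarrow\mathbb S_\xi$$
with the following properties.

(a) $\pi$ preserves the order, the operation $\wedge$, and infima of small decreasing sequences. Also $\pi(s\restriction j(\zeta))=\pi(s)\restriction\zeta$.

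(b) $\pi(m\restriction j(\xi))$ is trivial. If $t\le\pi(s)$, there is $s'\le s$ with $\pi(s')\le t$.

(c) $s\le j(\pi(s))$.

*Proof.* Enumerate $\mathcal T_\zeta$ as $\langle\tau^\zeta_\alpha:\alpha<\kappa^+\rangle$. Define $\rho_\zeta:{}^{<\mu}(\kappa^+)\to\mathcal T_\zeta$ by recursion on length. Let $\rho_\zeta(\emptyset)$ be trivial. Let $\rho_\zeta(\sigma^\frown\alpha)$ be $\tau^\zeta_\alpha$ if $\Vdash\tau^\zeta_\alpha\le\rho_\zeta(\sigma)$, and $\rho_\zeta(\sigma)$ otherwise. At limit lengths take the name for the infimum.

Since $\kappa\in j(I)$, the poset $j(\mathbb S_\zeta^+)$ adds a function $g_\zeta:\mu\to\kappa^+$ at the coordinate $(j(\zeta),\kappa)$. Let $m=(\emptyset,r^*)$, where $r^*$ is supported on $j[\kappa^+]$ and $r^*(j(\zeta))$ names
$$\inf_{i<\mu}\ j\bigl(\rho_\zeta(g_\zeta\restriction i)\bigr).$$
The infimum exists because $\mu<j(\kappa)$. The closure of $M$ gives $m\in M$.

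For $s=(c,r)\in\mathbb S_\xi^*$, put $\pi(s)=(\bar c,\bar r)$, where
$$\bar c(\zeta,\lambda)=c(j(\zeta),\lambda)\quad(\lambda\in I),\qquad \bar r(\zeta)=\rho_\zeta\bigl(c(j(\zeta),\kappa)\bigr).$$
This is a condition, because $c$ has fewer than $\kappa$ nontrivial entries with second coordinate $\kappa$. Part (a) follows from the definition of $\rho_\zeta$. Part (c) follows from $s\le m\restriction j(\xi)$ and the fact that $\pi(s)$ has support of size less than $\kappa$.

For (b), by mixing assume $t=(c',r')$ with $r'\le^*\bar r$. Extend $c$ by $j(c')$. For each nontrivial $r'(\zeta)$, append its index to $c(j(\zeta),\kappa)$. The resulting condition projects to $t$. ∎

Let $G$ be $\mathbb S_{\kappa^+}$-generic, let $G_\xi$ be its restriction to $\mathbb S_\xi$, and put $W_\xi=V[G_\xi]$. For $\xi\ge1$ we have $\kappa=\mu^+$ and $2^{<\mu}=\mu$ in $W_\xi$.

Let $C_\zeta\in W_{\zeta+1}$ be the closure in $\kappa$ of the set of long points of the $\zeta$-th generic club. Then:

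> $C_\zeta$ is contained, modulo a bounded set, in every club of $W_\zeta$.

Let $T_\zeta=C_\zeta\setminus\operatorname{acc}(C_\zeta)$. All points of $T_\zeta$ are long. Write $\operatorname{next}_\zeta(\alpha)=\min(C_\zeta\setminus(\alpha+1))$, which belongs to $T_\zeta$.

## 3. The main iteration

Given a graph $H$ on $\kappa$, say that $Z$ *covers* $A$ if, for every $\gamma<\kappa$, some small $F\subseteq Z\setminus\gamma$ contains a neighbor of every point of $A\cap\gamma$. Say that $H$ is *sparse on $Z$* if $Z$ has order type $\kappa$ and covers no unbounded subset of itself.

For $p\subseteq\xi\times\kappa\times\mu$, write
$$p\restriction\zeta=p\cap(\zeta\times\kappa\times\mu),\qquad p_{\zeta,i}=\{\alpha:(\zeta,\alpha,i)\in p\}.$$

By recursion in $V$ we define $\mathbb S_\xi$-names for posets $\mathbb R_\xi$, for $\xi\le\kappa^+$. Their conditions are small subsets of $\xi\times\kappa\times\mu$, ordered by reverse inclusion. We put
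$$\mathbb P_\xi=\{(s,p):s\in\mathbb S_\xi,\ s\Vdash p\in\dot{\mathbb R}_\xi\},$$
which is dense in $\mathbb S_\xi*\dot{\mathbb R}_\xi$. Each stage $\zeta$ is of one of two kinds.

- At a *graph stage* we have a $\mathbb P_\zeta$-name for a graph $H_\zeta$ that is sparse on $\kappa$.
- At a *rainbow stage* we have a $\mathbb P_\zeta$-name for a coloring $f_\zeta:[\kappa]^2\to\kappa$ with small color classes.

In $W_\xi$, a small set $p$ belongs to $\mathbb R_\xi$ if, for every $\zeta<\xi$ and $i<\mu$, we have $p\restriction\zeta\in\mathbb R_\zeta$ and the appropriate clause below holds. Forcing here is with $\mathbb R_\zeta$ over $W_\zeta$.

- **Graph stage.** $p_{\zeta,i}\subseteq T_\zeta$, and $p\restriction\zeta$ forces that $p_{\zeta,i}$ is $H_\zeta$-independent.
- **Rainbow stage.** If $\alpha<\alpha'$ are in $p_{\zeta,i}$, then $\operatorname{next}_\zeta(\alpha)\le\alpha'$. If $\alpha<\alpha'<\beta$ are in $p_{\zeta,i}$, then $p\restriction\zeta$ forces $f_\zeta(\alpha,\beta)\ne f_\zeta(\alpha',\beta)$.

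By induction, $\mathbb R_\xi$ is closed under unions of small chains, and $p'\cup p\in\mathbb R_\xi$ whenever $p'\le p\restriction\zeta$ in $\mathbb R_\zeta$. So the posets $\mathbb P_\xi$ form a chain of complete suborders, each with infima of small decreasing sequences. For $\xi<\kappa^+$ we have $|\mathbb R_\xi|\le\kappa$, so $\mathbb P_\xi$ is $\kappa^+$-c.c. and has size at most $\kappa^+$.

Use the usual bookkeeping to list, at unboundedly many stages, every nice $\mathbb P_\xi$-name ($\xi<\kappa^+$) for a graph on $\kappa$ or for a coloring with small color classes.

- If a coloring is listed at $\zeta$, it is $f_\zeta$.
- Suppose a graph $H$ is listed at $\zeta$. If $H$ is sparse on some $Z$ in $V^{\mathbb P_\zeta}$, let $H_\zeta$ be the copy of $H\restriction Z$ on $\kappa$ under the increasing enumeration. Otherwise let $H_\zeta$ have no edges.

The forcing for Theorem 1 is $\mathbb P_{\kappa^+}$.

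## 4. The chain condition

**Theorem 4.1.** For every $\xi<\kappa^+$, $\mathbb S_\xi$ forces that $\mathbb R_\xi$ is $\kappa$-c.c.

### Quotients

For $\xi<\kappa^+$, define in $W_\xi$
$$\mathbb Q_\xi=\{(s,y)\in j(\mathbb P_\xi):s\in\mathbb S_\xi^*,\ \pi(s)\in G_\xi\}.$$
By Lemma 2.2(b,c), forcing with $\mathbb Q_\xi$ over $W_\xi$ produces a $V$-generic filter $G^**R^*$ on $j(\mathbb P_\xi)$ and a lifting $j:W_\xi\to M[G^*]$. When we say that $q\in\mathbb Q_\xi$ forces a statement about $M[G^*][R^*]$, we mean forcing in $j(\mathbb P_\xi)$.

For $q=(s,y)$, write $q\restriction\zeta=(s\restriction j(\zeta),y\restriction j(\zeta))$. Lemma 2.2(a) gives three facts:

- $\mathbb Q_\xi$ is closed under infima of small decreasing sequences;
- $q\restriction\zeta\in\mathbb Q_\zeta$;
- if $r=(s',y')\le q\restriction\zeta$ in $\mathbb Q_\zeta$, then $r\wedge q=(s'\wedge s,\,y'\cup y)$ belongs to $\mathbb Q_\xi$.

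Define the *trace*, the *upper sets* and the *active coordinates* of $q=(s,y)$ by
$$\operatorname{tr}(q)=\{(\zeta,\alpha,i):\alpha<\kappa,\ (j(\zeta),\alpha,i)\in y\},$$
$$u_{\zeta,i}(q)=y_{j(\zeta),i}\setminus\kappa,\qquad \operatorname{act}(q)=\{\zeta<\xi:\exists i\ u_{\zeta,i}(q)\ne\emptyset\}.$$
All these sets are small. For $p\in\mathbb R_\xi$, write $q\parallel p$ if some $q'\le q$ in $\mathbb Q_\xi$ has $p\subseteq\operatorname{tr}(q')$.

For a rainbow stage $\zeta$, let $X_\zeta(q)$ be the $j(\mathbb P_\zeta)$-name for the set of $\gamma<\kappa$ such that
$$j(f_\zeta)(\gamma,\beta)=j(f_\zeta)(\alpha,\beta)$$
for some $i$ and some $\alpha<\beta$ in $y_{j(\zeta),i}$ with $\beta\ge\kappa$. This set is forced to be small, and it is empty unless $\zeta$ is active.

Call $q$ *settled* if it decides every $X_\zeta(q)$. In that case $q\restriction\zeta$ already decides $X_\zeta(q)$. The infimum of a small decreasing sequence of settled conditions is settled. So is the infimum of a decreasing $\omega$-sequence in which $q_{n+1}$ decides every $X_\zeta(q_n)$. In particular, settled conditions are dense.

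Suppose that $\mathbb R_\xi$ is already known to be $\kappa$-c.c. Then $j$ maps its maximal antichains pointwise onto maximal antichains. Hence $R=j^{-1}[R^*]$ is $\mathbb R_\xi$-generic over $W_\xi$, and $j$ lifts to $W_\xi[R]\to M[G^*][R^*]$. For any $\mathbb R_\xi$-generic $R$ over $W_\xi$, put
$$\mathbb Q_\xi/R=\{q\in\mathbb Q_\xi:q\parallel p\text{ for all }p\in R\}.$$
This is the usual quotient forcing, and it has the following properties.

**(Q1)** $q\parallel p$ if and only if $q\in\mathbb Q_\xi/R$ for some generic $R$ containing $p$.

**(Q2)** Forcing with $\mathbb Q_\xi/R$ over $W_\xi[R]$ produces a $\mathbb Q_\xi$-generic filter that induces $R$, and hence a lifting of $j$ to $W_\xi[R]$.

**(Q3)** If $q\in\mathbb Q_\xi/R$, then $\operatorname{tr}(q)$ is contained in a member of $R$. For each $p\in R$, some $q'\le q$ in $\mathbb Q_\xi/R$ has $p\subseteq\operatorname{tr}(q')$ and decides every $X_\zeta(q)$.

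The first two are general facts about quotients. For (Q3), apply (Q2) below $q$. The set $j(\operatorname{tr}(q))$ is contained in a member of $j(R)=R^*$, so the first assertion follows by elementarity. The second follows by genericity.

We do not claim that $\mathbb Q_\xi/R$ is $\mu$-closed. The synchronized pairs below are a substitute for closure.

### Tests and deadlines

Let $q\in\mathbb Q_\xi$ and $p\in\mathbb R_\xi$, with $\operatorname{tr}(q)\subseteq p$. A *test* of $(q,p)$ consists of a coordinate $\zeta$, an index $i$, and points of $p_{\zeta,i}\cup u_{\zeta,i}(q)$ arranged as in one row of this table.

| Stage $\zeta$ | Points | The test is *passed* if $q\restriction\zeta$ forces | Deadline |
|---|---|---|---|
| graph | $\alpha<\kappa\le\beta$ | $\alpha,\beta$ are not adjacent in $j(H_\zeta)$ | $\alpha$ |
| rainbow | $\alpha<\alpha'<\kappa\le\beta$ | $j(f_\zeta)(\alpha,\beta)\ne j(f_\zeta)(\alpha',\beta)$ | $\operatorname{next}_\zeta(\alpha)$ |
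| rainbow | $\alpha<\kappa\le\alpha'<\beta$ | $j(f_\zeta)(\alpha,\beta)\ne j(f_\zeta)(\alpha',\beta)$ | $0$ |

The set of tests is small, and tests occur only at active coordinates. A nonzero deadline at $\zeta$ belongs to $T_\zeta$. A passed test remains passed when the pair is extended.

**Lemma 4.2.** If every test of $(q,p)$ is passed, then $q\parallel p$.

*Proof.* Let $q=(s,y)$, and take $t\in G_\xi$ forcing $p\in\dot{\mathbb R}_\xi$. By Lemma 2.2(b,c) and genericity, there is $s'\le s,j(t)$ with $\pi(s')\in G_\xi$. We check, by induction on coordinates, that $s'$ forces $y\cup j(p)\in j(\dot{\mathbb R}_\xi)$.

Outside $j[\xi]$, the sections of $y\cup j(p)$ are those of $y$. The section at $(j(\zeta),i)$ is $p_{\zeta,i}\cup u_{\zeta,i}(q)$. Its part below $\kappa$ meets the requirements because $j(p)$ is a condition. The rest meets them because $y$ is a condition. The two parts are separated by $\kappa\in j(C_\zeta)$. The remaining requirements, which involve both parts, are exactly the tests. ∎

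### Synchronized pairs

Fix $\xi<\kappa^+$ and **assume Theorem 4.1 for all $\zeta<\xi$**.

In $V$, take a large regular $\chi$ and $K\prec H(\chi)$ of size $\kappa$, closed under small sequences, with $\kappa\subseteq K$. Write $K$ as the union of a continuous elementary chain $\langle K_\delta:\delta<\kappa\rangle$ of models of size less than $\kappa$. We require $\mu+1\subseteq K_0$. We also require $K_0$ to contain $\xi$, the iteration and its names, $m$, $\pi$, and a sufficiently large restriction of $j$. Any finitely many further objects of $V$ may be put in $K_0$.

Let $E\in V$ be a club of ordinals $\delta$ such that $K_\delta\cap\kappa=\delta$ and ${}^{<\mu}K_\gamma\subseteq K_\delta$ for all $\gamma<\delta$. A *level* is a long member of $E$. If $\delta$ is a level, then a small set belongs to $K_\delta$ exactly when it is a subset of $K_\delta$.

By recursion on $\zeta<\xi$, choose in $V$ names for clubs $E_\zeta\in W_\zeta$. Let $t_\zeta<\kappa$ be least such that
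$$C_\zeta\setminus t_\zeta\subseteq E_\zeta .$$
We require the following for every $\delta\in E_\zeta$.

**(E1)** $\delta\in E$ and $\zeta\in K_\delta$.

**(E2)** If $\eta\in K_\delta\cap\zeta$, then $t_\eta<\delta$ and $\delta\in\operatorname{acc}(C_\eta)$.

**(E3)** For every $\mathbb R_\zeta$-generic $R$ over $W_\zeta$, there is $N_\delta\prec H(\chi)[G_\zeta][R]$ with $G_\zeta,R\in N_\delta$ and $N_\delta\cap V=K_\delta$.

Condition (E2) holds on a club of $W_\zeta$, since $\langle C_\eta,t_\eta:\eta<\zeta\rangle\in W_\zeta$. For (E3), the $\kappa^+$-c.c. of $\mathbb P_\zeta$ gives $K[G_\zeta][R]\cap V=K$. By filtering this model, we find that $N_\delta$ exists for club many $\delta$ in $W_\zeta[R]$. Since $\mathbb R_\zeta$ is $\kappa$-c.c., a single club of $W_\zeta$ is forced to work.

**Definition.** Let $\eta\le\xi$ and let $\delta$ be a level. A pair $(q,p)\in\mathbb Q_\eta\times\mathbb R_\eta$ is a *$\delta$-pair* if:

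- $q\in K_\delta$ and $\operatorname{tr}(q)\subseteq p$;
- $t_\zeta<\delta$ for every $\zeta\in\operatorname{act}(q)$;
- every test with deadline less than $\delta$ is passed.

In a $\delta$-pair, any deadline $d\ge\delta$ at a coordinate $\zeta$ is a level belonging to $E_\zeta$.

Say that *$p$ matches $q$ below $\delta$* if
$$\operatorname{tr}(q)\subseteq p\quad\text{and}\quad p\cap(\operatorname{act}(q)\times\delta\times\mu)\subseteq\operatorname{tr}(q).\tag{$*$}$$

**Lemma 4.3.** Suppose that $\delta$ is a level, $q\in K_\delta$ is settled, $t_\zeta<\delta$ for all active $\zeta$, and $p$ matches $q$ below $\delta$. Then $(q,p)$ is a $\delta$-pair.

*Proof.* Let $q=(s,y)$, and consider a test at $(\zeta,i)$ with deadline less than $\delta$. If none of its points lies in $[\delta,\kappa)$, they all lie in $y_{j(\zeta),i}$. The test is then passed because $q$ is a condition.

Otherwise $\zeta$ is a rainbow stage, and exactly one of $\alpha,\alpha'$ lies in $[\delta,\kappa)$. The other one, and $\beta$, lie in $y_{j(\zeta),i}$. The decided value of $X_\zeta(q)$ is a small set belonging to $K_\delta$, so it is a subset of $\delta$. Hence the test is passed. ∎

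**Lemma 4.4.** Let $\zeta<\xi$ and let $\delta\in E_\zeta$ be long. If $q\in\mathbb Q_\zeta\cap K_\delta$, $p\in\mathbb R_\zeta$ and $q\parallel p$, then $(q,p)$ extends to a $\delta$-pair in $\mathbb Q_\zeta\times\mathbb R_\zeta$.

*Proof.* By (Q1), take a generic $R\ni p$ with $q\in\mathbb Q_\zeta/R$. Starting from $(q,p)$, build decreasing sequences $q_n\in K_\delta\cap\mathbb Q_\zeta/R$ and $p_n\in R$ such that
$$\operatorname{tr}(q_n)\subseteq p_{n+1},\qquad p_n\cap K_\delta\subseteq\operatorname{tr}(q_{n+1}),$$
and $q_{n+1}$ decides every $X_\eta(q_n)$. Such conditions exist by (Q3). Since $p_n\cap K_\delta\in K_\delta$, (E3) lets us choose $q_{n+1}$ in $K_\delta$.

Let $q'=\inf q_n$ and $p'=\bigcup p_n$. Then $q'\in\mathbb Q_\zeta\cap K_\delta$ is settled and $\operatorname{tr}(q')=p'\cap K_\delta$. Also $\operatorname{act}(q')\subseteq K_\delta\cap\zeta$. By (E2), Lemma 4.3 applies. ∎

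**Lemma 4.5.** Let $\ell<\mu$ be a limit ordinal. Suppose $\langle(q_k,p_k):k<\ell\rangle$ is decreasing, $(q_k,p_k)$ is a $\delta_k$-pair, and the $\delta_k$ strictly increase. Then $(\inf q_k,\bigcup p_k)$ is a $\delta$-pair, where $\delta$ is the least level above all $\delta_k$.

*Proof.* The first two clauses are clear. A test of the limit pair is a test of $(q_k,p_k)$ for all large $k$. If its deadline is below some $\delta_k$, it is passed. Otherwise its deadline is a level above all $\delta_k$, and so is at least $\delta$. ∎

**Lemma 4.6 (Main Lemma).** If $\eta\le\xi$ and $(q,p)\in\mathbb Q_\eta\times\mathbb R_\eta$ is a $\delta$-pair, then $q\parallel p$.

*Proof.* We use induction on $\eta$.

**Claim.** Suppose $(q,p)$ is a $\delta$-pair and $d$ is the least deadline of an unpassed test. Then $(q,p)$ extends to a $\delta'$-pair for some $\delta'>d$.

*Proof of the claim.* We have $d\ge\delta$. Let $\zeta<\eta$ be the coordinate of an unpassed test with deadline $d$, and put $\delta'=\operatorname{next}_\zeta(d)$. Both $d$ and $\delta'$ are long members of $E_\zeta$.

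Active coordinates belong to $K_\delta$. So for active $\zeta_0<\zeta_1$, (E2) gives
$$C_{\zeta_1}\setminus\delta\subseteq\operatorname{acc}(C_{\zeta_0}).$$
This has two consequences:

(i) Every test with deadline $d$ has coordinate $\zeta$.

(ii) No test with coordinate at least $\zeta$ has its deadline strictly between $d$ and $\delta'$.

The pair $(q\restriction\zeta,p\restriction\zeta)$ is a $\delta$-pair. By the induction hypothesis and (Q1), take an $\mathbb R_\zeta$-generic $R$ over $W_\zeta$ with $p\restriction\zeta\in R$ and $q\restriction\zeta\in\mathbb Q_\zeta/R$. Take $N_d$ and $N_{\delta'}$ from (E3). Let $u=\bigcup_iu_{\zeta,i}(q)$, which belongs to $K_d$.

We find $r\le q\restriction\zeta$ in $K_{\delta'}\cap\mathbb Q_\zeta/R$ that passes all tests of $(q,p)$ with deadline $d$.

*Graph stage.* In $W_\zeta[R]$, let $B$ be the set of $\alpha<\kappa$ for which no extension of $q\restriction\zeta$ in $\mathbb Q_\zeta/R$ forces that $\alpha$ has no $j(H_\zeta)$-neighbor in $u$.

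Force with $\mathbb Q_\zeta/R$ below $q\restriction\zeta$ and lift $j$. Every point of $B$ then has a neighbor in the small set $u\subseteq j(\kappa)\setminus\kappa$. For $\gamma<\kappa$ we have $j(B\cap\gamma)=B\cap\gamma$. By elementarity, $\kappa$ covers $B$ in $W_\zeta[R]$. Since $H_\zeta$ is sparse, $B$ is bounded.

Now $B\in N_d$, so $B\subseteq d$, and therefore $d\notin B$. This gives the required $r$. By elementarity it can be chosen in $N_{\delta'}$, and hence in $K_{\delta'}$.

*Rainbow stage.* The tests in question have $\alpha<d\le\alpha'<\kappa$. The set $x$ of their first points $\alpha$ is a small subset of $d$, so $x\in K_d$. In $N_d$, choose $r\le q\restriction\zeta$ in $\mathbb Q_\zeta/R$ that decides the small set
$$\{\gamma<\kappa:\exists\alpha\in x\ \exists\beta\in u\ \ j(f_\zeta)(\gamma,\beta)=j(f_\zeta)(\alpha,\beta)\}.$$
The decided value belongs to $K_d$, so it is a subset of $d$. Hence $r$ passes these tests.

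In both cases $r\parallel p\restriction\zeta$. By Lemma 4.4, extend $(r,p\restriction\zeta)$ to a $\delta'$-pair $(r',p')\in\mathbb Q_\zeta\times\mathbb R_\zeta$.

We check that $(r'\wedge q,\ p'\cup p)$ is a $\delta'$-pair. The first two clauses are clear. Its tests below coordinate $\zeta$ are those of $(r',p')$. Its other tests are tests of $(q,p)$. By (ii), those with deadline less than $\delta'$ have deadline at most $d$. They are passed by the minimality of $d$, by (i), and by the choice of $r$. This proves the claim.

Now start with the given pair and build a decreasing sequence of $\delta_k$-pairs $(q_k,p_k)$. Use Lemma 4.5 at limits. If some test is unpassed at stage $k$, let $d_k$ be the least deadline of such a test, and apply the claim. This gives
$$\delta_k\le d_k<\delta_{k+1}.$$

The process stops before stage $\mu$. Suppose not, and let $\gamma=\sup_{k<\mu}\delta_k$. Each stage has only a small set of tests. So for each $k$ there is $h(k)<\mu$ such that every deadline below $\gamma$ occurring at stage $k$ is less than $\delta_{h(k)}$. Since $\mu$ is regular and uncountable, some limit $\ell<\mu$ is closed under $h$.

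Every test at stage $\ell$ already occurs at an earlier stage. Hence every deadline below $\gamma$ at stage $\ell$ is less than $\delta_\ell$. This contradicts $\delta_\ell\le d_\ell<\gamma$.

So some extension of $(q,p)$ passes all its tests. Lemma 4.2 gives $q\parallel p$. ∎

**Corollary 4.7.** For every settled $q\in\mathbb Q_\xi$ there is $\delta<\kappa$ such that $q\parallel p$ for every $p\in\mathbb R_\xi$ that matches $q$ below $\delta$.

*Proof.* Choose the models above with $q\in K_0$. Take a level $\delta$ greater than $t_\zeta$ for every active $\zeta$. Apply Lemmas 4.3 and 4.6. ∎

We shall twice use the following observation. Regard $(*)$ as a property of $p$ with parameters $\operatorname{tr}(q)$, $\operatorname{act}(q)$ and $\delta$. Since $j$ maps small sets pointwise:

**(†)** If $(s,y)\in\mathbb Q_\xi$ has the same trace as $q$, then $y$ satisfies the $j$-image of $(*)$.

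*Proof of Theorem 4.1.* We use induction on $\xi$, so Corollary 4.7 is available. Let $\vec p=\langle p_\alpha:\alpha<\kappa\rangle\in W_\xi$ be a sequence in $\mathbb R_\xi$. Choose a settled $q=(s,y)\in\mathbb Q_\xi$ such that $s$ forces $j(\vec p)_\kappa\subseteq y$. Take $\delta$ from Corollary 4.7.

By (†) and elementarity, some $p\in\mathbb R_\xi$ matches $q$ below $\delta$ and contains some $p_\alpha$. Then $q\parallel p$. So an extension of $q$ forces that $j(\vec p)_\alpha$ and $j(\vec p)_\kappa$ are compatible. By elementarity, two terms of $\vec p$ are compatible. ∎

## 5. Proof of parts (1), (2) and (4)

Any $\kappa$-sequence from $\mathbb R_{\kappa^+}$ in $W_{\kappa^+}$ is, for some $\xi<\kappa^+$, a sequence from $\mathbb R_\xi$ that belongs to $W_\xi$. So $\mathbb R_{\kappa^+}$ is $\kappa$-c.c.

Thus $\mathbb P_{\kappa^+}$ is $\mu$-closed and $\kappa^+$-c.c., and it forces $\kappa=\mu^+$ and $2^{<\mu}=\mu$. Every subset of $\kappa$ in the final model lies in some $V^{\mathbb P_\xi}$ with $\xi<\kappa^+$. Hence the bookkeeping catches every relevant graph and coloring.

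Let $Y_{\zeta,i}$ be the union of the sets $p_{\zeta,i}$ over the generic filter. Any condition can be extended using a fresh index $i$. Therefore $\bigcup_{i<\mu}Y_{\zeta,i}$ equals $\kappa$ at a rainbow stage and $T_\zeta$ at a graph stage.

**Part (1).** Let $f=f_\zeta$. In $V^{\mathbb P_\zeta}$ there is a club $D$ of ordinals $\delta$ such that every color class meeting $[\delta]^2$ is contained in $[\delta]^2$. By Theorem 4.1, $D$ contains a club of $W_\zeta$. So $C_\zeta\setminus\gamma\subseteq D$ for some $\gamma<\kappa$.

The points of $Y_{\zeta,i}\setminus\gamma$ are separated by $D$. Hence two pairs from this set with the same color have the same maximum. By the rainbow clause they are equal. So the sets $Y_{\zeta,i}\setminus\gamma$, together with the singletons from $\gamma$, are $\mu$ rainbow sets with union $\kappa$.

**Part (2).** Let $H$ be listed at stage $\zeta$. Some $Y_{\zeta,i}$ has size $\kappa$, and it is $H_\zeta$-independent. So if $H$ is sparse on some set in $V^{\mathbb P_\zeta}$, it has an independent set of size $\kappa$ in the final model. We record the contrapositive.

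**(Cov)** If $H$ is listed at $\zeta$ and has no independent set of size $\kappa$ in the final model, then in $V^{\mathbb P_\zeta}$ every unbounded $Z\subseteq\kappa$ covers an unbounded subset of itself.

Taking $Z=\kappa$ gives (2).

**Part (4).** Let $c:[\kappa]^2\to2$, and apply (2) to the graph $c^{-1}\{1\}$. If there is an independent set of size $\kappa$, its singletons show that $c$ fails for color $1$.

Otherwise take $A$ as in (2). Recursively choose small sets $a_\gamma$ for $\gamma<\kappa$, each above all earlier ones. Let $a_\gamma$ contain a point $\alpha_\gamma\in A$ and a neighbor of each earlier $\alpha_\beta$. Pass to $\kappa$ of these sets with the same order type. No two of them span a rectangle of constant color $0$. ∎

## 6. Proof of part (3)

We need a reflection property of the intermediate models. The homogenization step resembles familiar arguments with ideals that have closed dense subsets (compare [HSZ]). Here Section 4 replaces closure.

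**Lemma 6.1.** For every $\xi<\kappa^+$, the following holds in $V^{\mathbb P_\xi}$. Let $A\subseteq\kappa$ be unbounded, let $\nu<\mu$, and let $g_\gamma:A\cap\gamma\to\nu$ for $\gamma\in A$. There are an unbounded $Z\subseteq A$ and $L\subseteq\nu$ such that, for every small partial function $h$ from $Z$ to $L$, there are arbitrarily large $\gamma\in A$ with
$$h\subseteq g_\gamma\quad\text{and}\quad g_\gamma[Z\cap\gamma]\subseteq L.$$

*Proof.* We may assume $A=\kappa$. Work in $W_\xi$, and write $\mathbb Q=\mathbb Q_\xi$ and $\mathbb R=\mathbb R_\xi$. Fix $\nu$, a $\mathbb P_\xi$-name for the sequence $\vec g$, and $p^0\in\mathbb R$. It suffices to prove the conclusion in $W_\xi[R]$ for some generic $R\ni p^0$. Let $g^*$ be the $j(\mathbb P_\xi)$-name for $j(\vec g)_\kappa$.

**Step 1: twins.** A *twin* is a pair $(q,r)$ of settled conditions of $\mathbb Q$ with equal traces. Twins are closed under infima of small decreasing sequences.

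If $q,r\in\mathbb Q/R$, then $(q,r)$ extends to a twin. To see this, use (Q3) $\omega$ times, alternately extending each condition to absorb the trace of the other and to decide its own sets $X_\zeta$. Then take infima.

Conversely, the two members of a twin $(q,r)$ lie in a common quotient $\mathbb Q/R$. Let $D$ be the set of $p\in\mathbb R$ that force $q\in\mathbb Q/\dot R$. By Corollary 4.7 and (Q1), there is $\delta$ such that every $p$ matching $q$ below $\delta$ has an extension in $D$. By (†) and elementarity, $r$ has an extension $(s',y')\in\mathbb Q$ with $s'\Vdash y'\in j(D)$. Force with $\mathbb Q$ below $(s',y')$. Then $R^*$ meets $j(D)$, so the induced filter $R$ meets $D$. Thus $q,r\in\mathbb Q/R$.

**Step 2: choosing $L$.** For a generic $R$, $q\in\mathbb Q$ and $n<\nu$, define in $W_\xi[R]$
$$B_n(q)=\{\alpha<\kappa:\text{no }q'\le q\text{ in }\mathbb Q/R\text{ forces }g^*(\alpha)=n\}.$$
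This set grows as $q$ is strengthened. Say that a twin $(q,r)$ *kills* $n$ if $r$ forces, in $\mathbb Q$ over $W_\xi$, that $\kappa\in j(B_n(q))$. Here $B_n(q)$ is computed from the induced filter $R$. Stronger twins then also kill $n$.

By Lemma 4.2, there is a twin whose trace contains $p^0$. Go through $n<\nu$, passing to a stronger twin that kills $n$ whenever one exists, and taking infima at limits. Let $(q,r)$ be the final twin, and let $L$ be the set of $n$ it does not kill. No stronger twin kills a member of $L$.

Fix a generic $R$ with $q,r\in\mathbb Q/R$. Then $p^0\in R$ by (Q3). In $W_\xi[R]$, put
$$\mathcal U=\{X\subseteq\kappa:r\Vdash_{\mathbb Q/R}\kappa\in j(X)\}.$$
This is a proper normal filter containing the clubs and the set of long ordinals. For $n\notin L$ we have $B_n(q)\in\mathcal U$.

For $n\in L$ and $q'\le q$ in $\mathbb Q/R$, we have $\kappa\setminus B_n(q')\in\mathcal U$. Otherwise, by (Q2), some $r'\le r$ in $\mathbb Q/R$ forces in $\mathbb Q$ that $\kappa\in j(B_n(q'))$. A twin below $(q',r')$ would then kill $n$.

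**Step 3: choosing $Z$.** Set up the models of Section 4 with $\xi+1$ in place of $\xi$ and with $q,g^*\in K_0$. By normality, the following set $Z$ belongs to $\mathcal U$. It consists of the long $\alpha\in E_\xi$ such that:

(a) $\alpha\in B_n(q)$ for all $n\notin L$;

(b) $\alpha\notin B_n(q')$ for all $n\in L$ and all $q'\le q$ in $K_\alpha\cap\mathbb Q/R$.

**Step 4: realizing $h$.** Let $h$ be a small partial function from $Z$ to $L$. Enumerate its domain increasingly as $\langle\alpha_k:k<\ell\rangle$, and let $\alpha_\ell$ be a larger long member of $E_\xi$. Choose $p\in R$ forcing that $q\in\mathbb Q/\dot R$ and that (b) holds for every point of $\operatorname{dom}h$.

Given $p'\le p$, we build in $W_\xi$ a decreasing sequence of $\alpha_k$-pairs $(q_k,p_k)\le(q,p')$, for $k\le\ell$, such that
$$q_{k+1}\Vdash g^*(\alpha_k)=h(\alpha_k).$$

- For $k=0$, use Lemma 4.4.
- Given $(q_k,p_k)$, use Lemma 4.6 and (Q1) to take a generic $R'\ni p_k$ with $q_k\in\mathbb Q/R'$. Since $q_k\in K_{\alpha_k}$, (b) gives an extension of $q_k$ in $\mathbb Q/R'$ that forces the required value. By (E3), choose it in $K_{\alpha_{k+1}}$. Apply Lemma 4.4 to this extension and $p_k$.
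- At a limit $k$, Lemma 4.5 shows that the infimum is a $\delta$-pair for some $\delta\le\alpha_k$. Apply Lemma 4.6, and then Lemma 4.4 at $\alpha_k$.

Finally $q_\ell\parallel p'$, by Lemma 4.6. Since $p'\le p$ was arbitrary, genericity gives $q'\le q$ in $\mathbb Q/R$ forcing $h\subseteq g^*$.

Force with $\mathbb Q/R$ below $q'$. Then $j(h)=h\subseteq j(\vec g)_\kappa$. By (a), $j(\vec g)_\kappa$ maps $Z=j(Z)\cap\kappa$ into $L$. Elementarity gives arbitrarily large $\gamma$ as required. ∎

*Proof of part (3).* Suppose $H$ has no independent set of size $\kappa$ in the final model. Choose a stage $\xi\ge1$ at which $H$ is listed, and work in $V^{\mathbb P_\xi}$. We prove the following by induction on $k<\omega$.

**$\Phi_k$:** For every unbounded $A\subseteq\kappa$ there is $\gamma<\kappa$ such that every partition of $A\cap\gamma$ into fewer than $\mu$ pieces has a piece containing a clique of type $\mu+k$.

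By the Erdős–Rado relation $\kappa\to(\kappa,\mu+1)^2$, every unbounded set contains a clique of type $\mu$. Since $\mu$ is regular, $\Phi_0$ follows.

Assume $\Phi_k$, and suppose that $A$ is a counterexample to $\Phi_{k+1}$. Bad partitions restrict to bad partitions. So there are a single $\nu<\mu$ and functions $g_\gamma:A\cap\gamma\to\nu$, for $\gamma\in A$, none of which is constant on a clique of type $\mu+k+1$.

Take $Z$ and $L$ from Lemma 6.1. By (Cov), $Z$ covers an unbounded $A'\subseteq Z$. Let $\gamma_0$ witness $\Phi_k$ for $A'$.

Choose pairwise disjoint small sets $F_n\subseteq Z\setminus\gamma_0$, for $n\in L$, each containing a neighbor of every point of $A'\cap\gamma_0$. By Lemma 6.1 there is $\gamma>\gamma_0$ such that $g_\gamma$ has constant value $n$ on each $F_n$ and maps $Z\cap\gamma$ into $L$.

For $\alpha\in A'\cap\gamma_0$, choose a neighbor $v(\alpha)\in F_{g_\gamma(\alpha)}$. The function $v$ has small range. By the choice of $\gamma_0$, it has a constant value $v^*$ on some clique $C$ of type $\mu+k$. Then $C\cup\{v^*\}$ is a clique of type $\mu+k+1$ on which $g_\gamma$ is constant. This is a contradiction.

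Thus $H$ has cliques of type $\mu+k$ for all $k<\omega$. This completes the proof of Theorem 1. ∎

## 7. Sharpness

At $\omega_2$, part (3) cannot be extended to $\omega_1+\omega$ in any model of CH and (1). The second half of the next proof follows the classical construction of negative polarized relations from Kurepa-type guessing, which goes back to Prikry.

**Proposition 7.1.** Assume CH, and assume that every countable-to-one coloring of $[\omega_2]^2$ has a rainbow set of size $\aleph_2$. Then $\omega_2\not\to(\omega_1+\omega)^2_2$.

*Proof.* Fix countable-to-one maps $e_\beta:\beta\to\omega_1$, for $\beta<\omega_2$, any two of which agree at all but countably many points of their common domain. Such maps exist in ZFC (see [T2, Chapter 6]).

We first show that any $\aleph_2$ functions $h_\beta:\omega_1\to\omega_1$ are eventually dominated by a single function. We may assume that they increase with $\beta$ modulo countable sets. Let $D_\beta$ be the club of closure points of $h_\beta$. The coloring
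$$f(\alpha,\beta)=\bigl(\beta,\ \min(D_\beta\setminus(e_\beta(\alpha)+1))\bigr)$$
is countable-to-one. Take a rainbow set $X$ of size $\aleph_2$, and $\delta<\omega_2$ with $X\cap\delta$ uncountable. For $i<\omega_1$, choose distinct $\alpha_i,\alpha_i'\in X\cap\delta$ with $i\le e_\delta(\alpha_i)\le e_\delta(\alpha_i')$.

Let $\beta\in X\setminus\delta$. For all large $i$, the maps $e_\beta$ and $e_\delta$ agree at $\alpha_i$ and $\alpha_i'$. Since $X$ is rainbow, $D_\beta$ then meets $(e_\delta(\alpha_i),e_\delta(\alpha_i')]$. So $h_\beta(i)<e_\delta(\alpha_i')$, which proves the domination claim.

Now fix distinct $x_\beta\in{}^{\omega_1}2$, for $\beta<\omega_2$. For countably infinite $F\subseteq\omega_2$, put $F_i=\{x_\beta\restriction i:\beta\in F\}$. By CH there are $\aleph_2$ sets $F$ and only $\aleph_1$ possible values of $F_i$. By the domination claim, there are countable families $\mathcal A_i$ of subsets of ${}^i2$ such that each $F$ has $F_i\in\mathcal A_i$ for all large $i$.

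Choose $b_i:{}^i2\to2$ nonconstant on every infinite member of $\mathcal A_i$. Put $c(\alpha,\beta)=b_i(x_\beta\restriction i)$, where $i=e_\beta(\alpha)$.

Fix a countably infinite $F$. For all but countably many $\alpha<\min F$, the value $i=e_\beta(\alpha)$ is the same for all $\beta\in F$, and $F_i$ is an infinite member of $\mathcal A_i$. For these $\alpha$, the coloring $c$ is not constant on $\{\alpha\}\times F$. So no set of type $\omega_1+\omega$ is homogeneous. ∎

Part (4) implies the failure of $\square(\mu^+)$ by [RZ], so it requires at least a weakly compact cardinal. With CH, even the original relation of [ACS] requires large cardinals.

**Proposition 7.2.** Assume CH, and let $S\subseteq\omega_2$ be a nonreflecting stationary set of ordinals of cofinality $\omega$. Then some 2-bounded coloring of $[\omega_2]^2$ has no rainbow set of size $\aleph_2$.

*Proof.* For $\delta\in S$, enumerate the cofinal subsets of $\delta$ of type $\omega$ as $\langle a_{\delta,i}:i<\omega_1\rangle$. By [S1], there is $c:[\omega_2]^2\to\omega_1$ such that, for all unbounded $A,B$ and all $i<\omega_1$, some $\delta\in A$ and $\beta\in B$ satisfy $\delta<\beta$ and $c(\delta,\beta)=i$.

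Fix $\beta<\omega_2$. Since $S$ does not reflect, the standard disjointification lemma gives pairwise disjoint tails of the sets $a_{\delta,c(\delta,\beta)}$, for $\delta\in S\cap\beta$. Choose two points $\alpha,\alpha'$ from each tail, and give $\{\alpha,\beta\}$ and $\{\alpha',\beta\}$ the same color. Make no other identifications.

Let $X$ be unbounded. For each $\delta\in S\cap\operatorname{acc}(X)$, some $a_{\delta,i}$ is contained in $X$. One value of $i$ works for unboundedly many $\delta$. Choose such a $\delta$ and a larger $\beta\in X$ with $c(\delta,\beta)=i$. Then $X$ is not rainbow. ∎

Thus CH together with the relation of [ACS] refutes $\square_{\omega_1}$, and so makes $\omega_2$ Mahlo in $L$.

The exact consistency strength of Theorem 1 is not determined here. We also leave open whether $\omega_2\to(\omega_2,\omega_1+\omega)^2$ is consistent.
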